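\documentclass[12pt,a4paper]{amsart}
\usepackage{a4wide}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\NK}{\mathcal N_K}
\def\d{{\rm d}}

\begin{document}

\title[Local Limit Theorem on the line]{Local Limit Theorem for symmetric iterated function systems on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Local Limit Theorem for every finite symmetric Iterated Function System of increasing homeomorphisms of the line without a discrete orbit: the distribution at time $n$, multiplied by $\sqrt{2\pi n}$, converges to an explicitly normalized stationary Radon measure, whatever the starting point. In the coordinate defined by this measure the trajectories obey the invariance principle and a Berry--Esseen estimate of the optimal order $n^{-1/2}$, with a constant depending only on the smallest of the probabilities. No smoothness, contraction or condition at infinity is required.
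\end{abstract}

\maketitle

\section{Introduction}

Random compositions of homeomorphisms have become a standard tool in the theory of groups acting on one-dimensional manifolds (see \cite{DNR}). On the circle their long-time behaviour is well understood (see \cite{DKN, Mal}). On the line the stationary measures may be infinite, and less is known.

We consider finitely many increasing homeomorphisms of $\R$, each chosen with the same probability as its inverse. Deroin, Kleptsyn, Navas and Parwani \cite{DKNP} proved that the resulting Markov chain $X_n^x$ is recurrent. In the absence of discrete orbits they also proved that the stationary Radon measure $\nu$ is unique up to a factor and that the ratio ergodic theorem holds from every point. Uniqueness was later extended to a class of non-symmetric systems in \cite{BBS}. These results do not say how likely the chain is to be in a given interval at a given time, nor whether its distributions converge after rescaling. To our knowledge both questions have remained open outside special families. We answer them by showing that, for an explicit normalization of $\nu$,
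$$
\lim_{n\to\infty}\sqrt{2\pi n}\;\Prob(X_n^x\in I)=\nu(I)
$$
for every point $x$ and every bounded interval $I$.

For translations this is the classical theorem (see \cite{Stone}). For affine maps, recurrence was studied in \cite{BBE} and local limit theorems in \cite{LP}. For certain interval maps whose endpoints are neutral on average, central limit, arcsine and Darling--Kac laws are given in \cite{GH, HY, NNTY}. In all these cases the motion far from a compact set is governed by an ordinary random walk, whereas a general system has no such structure. By \cite{DKNP} it can be turned into a martingale with bounded increments, but the conditional variance depends on the position in an uncontrolled way. Moreover, even for constant conditional variance, martingale theory gives only the rate $n^{-1/2}\log n$ in the Central Limit Theorem (see \cite{Bolt}), which is too weak to detect bounded intervals.

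\

Section 2 fixes the notation and quotes the facts we need from \cite{DKNP}. In Section 3 we normalize the stationary measure and pass to the martingale coordinate.

A coupling based on the order of the line is described in Section 4. It gives Gaussian upper bounds.

In Section 5 we show that the variance averages out along trajectories, and deduce the invariance principle (Theorem \ref{IP}).

The main work is done in Section 6, where an induction on scales turns this qualitative statement into the Berry--Esseen estimate (Theorem \ref{BE}). The induction closes because the second primitive of the error is an antisymmetric kernel.

The Local Limit Theorem (Theorem \ref{LLT}) is derived in Section 7. Section 8 contains applications to occupation times and to left-ordered groups.

\section{Notation}

Let $H^+$ be the group of increasing homeomorphisms of $\R$. A {\it symmetric system} is a pair $(\Gamma,p)$, where $\Gamma=\Gamma^{-1}$ is a finite subset of $H^+$ and $p$ is a probability distribution on $\Gamma$ with $p(g)=p(g^{-1})>0$. The group generated by $\Gamma$ is denoted by $G$. An orbit of $G$ is {\it discrete} if it has no accumulation point in $\R$. We call the system {\it non-lattice} if there is no discrete orbit. In particular, such a system has no common fixed point.

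Let $w_n=g_n\circ\cdots\circ g_1$, where $g_1,g_2,\ldots$ are independent with law $p$, and put
$$
X_n^x=w_n(x),\qquad Pf(x)=\sum_{g\in\Gamma}p(g)f(g(x)).
$$
A Radon measure $\nu$ is {\it stationary} if $\int Pf\,\d\nu=\int f\,\d\nu$ for every continuous $f$ with compact support. The following statement combines Theorem 5.1, Lemmas 4.1 and 6.3, and Theorem 6.5 of \cite{DKNP}.

\begin{thm}[\cite{DKNP}]\label{known}
A non-lattice symmetric system has a non-zero stationary Radon measure, unique up to a constant factor. This measure has no atoms and gives infinite mass to every half-line.
\end{thm}

The maps $w_n$ and $w_n^{-1}$ have the same law. Hence the chain is its own dual in the sense of Siegmund \cite{Sieg}: for all $x,y$ and $u\le v$,
\begin{equation}\label{dual}
\Prob(X_n^x\le y)=\Prob(X_n^y\ge x),\qquad \Prob(X_n^x\in[u,v])=\Prob(X_n^u\le x\le X_n^v).
\end{equation}
For a locally Lipschitz function $f$ the second identity gives
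\begin{equation}\label{incr}
P^nf(v)-P^nf(u)=\int f'(t)\,\Prob(X_n^t\in[u,v])\,\d t.
\end{equation}

Integrals without limits are taken over $\R$, and $\|\cdot\|$ is the supremum norm. We write $\Phi$ for the standard normal distribution function and $\varphi_t$ for the centred normal density of variance $t$. The symbol $\varphi_0$ stands for the Dirac mass at $0$. Finally,
$$
S_tf=\varphi_t*f,\qquad D_n=P^n-S_n,\qquad \psi_c(y)=(c-y)^+.
$$

\section{Normalization}

The change of coordinates in this section, together with the Lipschitz and displacement bounds, is due to Deroin {\it et al.} (see Section 8 of \cite{DKNP}). We include the proofs because we need the value of the normalizing constant and the uniformity of the bounds.

For $g\in H^+$ and $c\in\R$ put
$$
A_g(c)=\int_{g^{-1}(c)}^c (g(x)-c)\,\d x.
$$
This oriented integral is non-negative and vanishes only when $g(c)=c$. A symmetric system will be called {\it normalized} if the Lebesgue measure is stationary and $\sum_g p(g)A_g(0)=1/2$. For $K\ge2$ let $\NK$ be the class of normalized systems with $\min p\ge 1/K$. Discrete orbits are allowed in $\NK$.

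Given a measure $\nu$ without atoms, let $h(x)=\nu([0,x])$ for $x\ge0$ and $h(x)=-\nu([x,0])$ for $x<0$.

\begin{prop}\label{reduction}
Let $(\Gamma,p)$ be a non-lattice symmetric system and let $K=1/\min p$. There is exactly one stationary Radon measure $\nu$ with
\begin{equation}\label{norm}
\sum_{g\in\Gamma}p(g)\int_{J_g}|h(g(x))|\,\nu(\d x)=\frac12,
\end{equation}
where $J_g$ is the interval with endpoints $0$ and $g^{-1}(0)$. For this measure, $h(X_n^x)$ is the trajectory of $h(x)$ under a non-lattice system belonging to $\NK$.
\end{prop}

The proof rests on a lemma.

\begin{lem}\label{basic}
If the Lebesgue measure is stationary for a symmetric system, then $\sum_gp(g)g(x)=x$ for all $x$, and $\sum_gp(g)A_g(c)$ does not depend on $c$. If the system belongs to $\NK$, then every $g\in\Gamma$ is $K$-Lipschitz and
$$
|g(c)-c|\le K,\qquad \sum_{g\in\Gamma}p(g)(g(c)-c)^2\ge\frac12\qquad\text{for $c\in\R$}.
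$$
\end{lem}

\begin{proof}
By symmetry, stationarity of the Lebesgue measure means that
\begin{equation}\label{length}
\sum_{g\in\Gamma}p(g)(g(y)-g(x))=y-x\qquad\text{for $x\le y$}.
\end{equation}
Thus $\sum_gp(g)g(x)-x$ is a constant $d$. The formula for the integral of an inverse function gives
$$
A_g(b)-A_g(a)=\int_a^b\big(g(x)+g^{-1}(x)-2x\big)\,\d x.
$$
So the non-negative function $\sum_gp(g)A_g$ is affine with slope $2d$. It must be constant, and $d=0$.

Let the system belong to $\NK$. The Lipschitz bound follows from \eqref{length}. If $|g(c)-c|=t$, then $|g(x)-c|\ge t-K|x-c|$, whence $A_g(c)\ge t^2/(2K)$. Since $p(g)A_g(c)\le1/2$, we get $t\le K$. Finally, $A_g(c)\le|g(c)-c|\,|g^{-1}(c)-c|$, and the last claim follows from the Cauchy--Schwarz inequality and symmetry.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reduction}]
Take any non-zero stationary $\nu$. By Theorem \ref{known}, $h$ is a continuous non-decreasing map onto $\R$, and it sends $\nu$ to the Lebesgue measure. Stationarity shows that the elements of $\Gamma=\Gamma^{-1}$ preserve $\nu$-null sets. Therefore $\hat g\circ h=h\circ g$ defines an element $\hat g\in H^+$. The maps $\hat g$, with the probabilities added when two of them coincide, form a symmetric system for which the Lebesgue measure is stationary. If it had a discrete orbit $O$, the right endpoints of the intervals $h^{-1}(o)$, $o\in O$, would form a discrete orbit of $G$. So the new system is non-lattice.

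The left-hand side of \eqref{norm} equals $\sum_gp(g)A_{\hat g}(0)$, which is positive. It is multiplied by $\lambda^2$ when $\nu$ is replaced with $\lambda\nu$, so exactly one $\lambda>0$ gives \eqref{norm}.
\end{proof}

In what follows $\nu$ and $h$ are always normalized by \eqref{norm}. The letter $C$ denotes constants which depend only on $K$ and may change from line to line.

We record some consequences of Lemma \ref{basic}. The class $\NK$ is invariant under conjugation by translations. For a system in $\NK$ the process $X_n^x$ is a martingale with increments bounded by $K$, so the Azuma--Hoeffding inequality gives
\begin{equation}\label{azuma}
\Prob\Big(\max_{i\le n}|X_i^x-x|\ge t\Big)\le2e^{-t^2/(2K^2n)},\qquad
\E\exp\Big(\frac2{\sqrt n}\max_{i\le n}|X_i^x-x|\Big)\le C.
\end{equation}
Put $k_n(x,c)=P^n\psi_c(x)-\psi_c(x)$. By the martingale property this equals $\E(c-X_n^x)^+$ for $c\le x$ and $\E(X_n^x-c)^+$ for $c\ge x$. Hence
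\begin{equation}\label{kbound}
0\le k_n(x,c)\le C\sqrt n\,e^{-|x-c|/\sqrt n}
\end{equation}
and
\begin{equation}\label{kint}
\int k_n(x,c)\,\d c=\frac12\,\E(X_n^x-x)^2,\qquad \int k_n(x,c)\,\d x=\frac n2.
\end{equation}
To check the last identity, note that $\int k_1(x,c)\,\d x=\sum_gp(g)A_g(c)=1/2$, that $k_n(\cdot,c)=\sum_{i<n}P^ik_1(\cdot,c)$, and that $P$ preserves Lebesgue integrals.

\section{Auxiliary results}

Here the system belongs to $\NK$. Two of its trajectories need never meet, but they do cross, and from then on their order can be kept fixed. Couplings of this kind are classical for monotone chains. On the circle, order is used in place of contraction to compare two distributions in \cite{SZ}.

\begin{lem}\label{cross}
Let $u\le v$. There exist a Markovian coupling $(U_n,V_n)$ of the trajectories starting from $u$ and $v$, and a stopping time $\tau$, such that
$$
V_\tau<U_\tau\le V_\tau+2K,\qquad \Prob(\tau>n)\le C\,\frac{v-u+1}{\sqrt n}\quad\text{for $n\ge1$},
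$$
and after time $\tau$ both points are moved by the same maps.
\end{lem}

\begin{proof}
Move the points independently until $\tau=\min\{i:V_i<U_i\}$, and together afterwards. Then $Z_i=V_{i\wedge\tau}-U_{i\wedge\tau}+2K$ is a non-negative martingale starting from $d=v-u+2K$. Its increments are bounded by $2K$, and before $\tau$ their conditional variance is at least $1$. We may assume $d<\sqrt n$. Let $\rho=\min\{i:Z_i\ge\sqrt n\}$ and $T=\tau\wedge\rho\wedge n$. The maximal inequality gives $\Prob(\rho<\infty)\le d/\sqrt n$. Since $Z_T\le\sqrt n+2K\le2\sqrt n$, optional stopping gives
$$
\E T\le\E Z_T^2\le2\sqrt n\,\E Z_T=2d\sqrt n.
$$
Therefore $\Prob(\tau>n)\le\Prob(\rho<\infty)+\Prob(T=n)\le3d/\sqrt n$.
\end{proof}

\begin{lem}\label{upper}
For $n\ge1$, $x\in\R$ and $u\le v$ we have
\begin{equation}\label{conc}
\Prob(X_n^x\in[u,v])\le C\,\frac{v-u+1}{\sqrt n}.
\end{equation}
If $I$ is an interval of length at most $2K$ and $u\in I$, then
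\begin{equation}\label{gauss}
\Prob(X_n^x\in I)\le\frac C{\sqrt n}\exp\Big(-\frac{\dist(x,I)^2}{8K^2n}\Big)\le\frac C{\sqrt n}\,e^{-2|x-u|/\sqrt n}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{dual}, the probability in \eqref{conc} equals $\Prob(V_n\ge x)-\Prob(U_n>x)$. On the event $\{\tau\le n\}$ we have $V_n<U_n$, so this difference is at most $\Prob(\tau>n)$.

For \eqref{gauss} put
$$
M(r)=\sup\{\Prob(X_n^x\in I):\ n\ge0,\ \dist(x,I)\ge r\}.
$$
Suppose that $\dist(x,I)\ge r\ge6K$. Before it enters $I$, the trajectory has to reach distance at least $r/2$ from $x$. When this first happens, its distance from $I$ is at least $r/2-K\ge r/3$. The strong Markov property and \eqref{azuma} yield
\begin{equation}\label{step}
\Prob(X_n^x\in I)\le2e^{-r^2/(8K^2n)}M(r/3).
\end{equation}
Choose $\eta>0$ with $2e^{-1/(8K^2\eta)}\le1/3$. Using \eqref{step} for $n\le\eta r^2$ and \eqref{conc} for $n>\eta r^2$, we obtain
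$$
rM(r)\le\max\{C,\ (r/3)M(r/3)\}\qquad\text{for $r\ge6K$}.
$$
As $rM(r)\le6K$ for $r\le6K$, it follows that $M(r)\le C/r$ for all $r>0$. Now take $r=\dist(x,I)$. If $r\ge\max\{6K,\sqrt n\}$, then \eqref{gauss} follows from \eqref{step}. Otherwise it follows from \eqref{conc}.
\end{proof}

\section{Invariance principle}

Put $q_n(x)=\E(X_n^x-x)^2$. The identities \eqref{kint} show that $q_n$ is equal to $n$ on average. We need this to hold approximately at every point.

\begin{lem}\label{variance}
As $n\to\infty$, the ratio $q_n(x)/n$ tends to $1$, uniformly in $x\in\R$ and over all systems in $\NK$.
\end{lem}

\begin{proof}
Take a sequence of systems in $\NK$, indexed by $j$, together with times $n=n_j\to\infty$ and starting points. After conjugation by translations, all the starting points equal $0$. It is enough to find a subsequence along which $q_n(0)/n\to1$.

Let $\lambda_j$ be the average of the laws of $X_i^0/\sqrt n$ over $0\le i<n$. These measures are tight by \eqref{azuma}, and $\lambda_j(J)\le C|J|+C/\sqrt n$ for every interval $J$ by \eqref{conc}. So we may assume that they converge weakly to an absolutely continuous probability measure $\lambda$.

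For $\varepsilon\in\{1/2,1/3,\ldots\}$ put $m=\lfloor\varepsilon n\rfloor$ and $v_{j,\varepsilon}(x)=q_m(x\sqrt n)/m$. These functions take values in $[0,K^2]$. If $a=X_m^x-x$ and $b=X_m^y-y$, then $\E|a-b|\le2|x-y|$ by \eqref{length}, and so
$$
|q_m(x)-q_m(y)|\le\big(\E|a-b|\big)^{1/2}\big(\E(|a|+|b|)^3\big)^{1/2}\le C|x-y|^{1/2}m^{3/4}.
$$
Thus, for fixed $\varepsilon$, the functions $v_{j,\varepsilon}$ are equicontinuous. Passing to a further subsequence, we may assume that $v_{j,\varepsilon}\to v_\varepsilon$ locally uniformly for each $\varepsilon$.

Orthogonality of martingale increments gives $\E q_m(X_i^0)=q_{i+m}(0)-q_i(0)$. Summing over $i<n$, we find
$$
\int v_{j,\varepsilon}\,\d\lambda_j=\frac1{nm}\sum_{i<m}\big(q_{n+i}(0)-q_i(0)\big).
$$
Each term of the last sum differs from $q_n(0)$ by at most $K^2m$. Hence
\begin{equation}\label{close}
\limsup_{j\to\infty}\Big|\frac{q_n(0)}n-\int v_\varepsilon\,\d\lambda\Big|\le K^2\varepsilon.
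\end{equation}

Let $\zeta$ be a smooth function with compact support. The two identities \eqref{kint} give
$$
\int\zeta(x)(v_{j,\varepsilon}(x)-1)\,\d x=\frac2{m\sqrt n}\iint\Big(\zeta\Big(\frac x{\sqrt n}\Big)-\zeta\Big(\frac c{\sqrt n}\Big)\Big)k_m(x,c)\,\d x\,\d c.
$$
Substitute $x=c+z$ and use \eqref{kbound} together with
$$
\int\Big|\zeta\Big(\frac{c+z}{\sqrt n}\Big)-\zeta\Big(\frac c{\sqrt n}\Big)\Big|\,\d c\le|z|\int|\zeta'|.
$$
In the limit we get $|\int\zeta(v_\varepsilon-1)|\le C\sqrt\varepsilon\int|\zeta'|$. The functions $v_\varepsilon$ are uniformly bounded, and the density of $\lambda$ can be approximated in $L^1$ by functions $\zeta$. Therefore $\int v_\varepsilon\,\d\lambda\to1$ as $\varepsilon\to0$, and \eqref{close} gives the claim.
\end{proof}

\begin{thm}\label{IP}
For any sequence of systems in $\NK$, any points $x_j$ and any times $n_j\to\infty$, the processes $(X^{x_j}_{\lfloor n_jt\rfloor}-x_j)/\sqrt{n_j}$, $t\ge0$, converge in law to standard Brownian motion. In particular, the processes $h(X^x_{\lfloor nt\rfloor})/\sqrt n$ do so for every non-lattice symmetric system and every $x\in\R$.
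\end{thm}

\begin{proof}
Write $n=n_j$ and $X_i=X_i^{x_j}$. The increments are bounded. By the martingale invariance principle (Theorem 18.2 in \cite{Bill}), it suffices to show that $n^{-1}\sum_{i<nt}q_1(X_i)\to t$ in probability for every $t$.

Given $\varepsilon>0$, use Lemma \ref{variance} to fix $m$ with $\|q_m/m-1\|\le\varepsilon$ throughout $\NK$. Cut the sum into blocks of length $m$. The block starting at time $i$ is bounded by $K^2m$, and its conditional mean at that time is $q_m(X_i)$. The differences between the blocks and their conditional means are bounded and orthogonal, so their sum is $O(\sqrt n)$ in $L^2$. Hence the normalized sum lies within $\varepsilon t+o(1)$ of $t$ in probability. The last assertion follows from Proposition \ref{reduction}.
\end{proof}

Define
$$
F_n(x,y)=\Prob(X_n^x\le y)-\Phi\Big(\frac{y-x}{\sqrt n}\Big),
$$
and let $b_n$ be the supremum of $|F_n(x,y)|$ over all $x,y$ and all systems in $\NK$. Since $\Phi$ is continuous, Theorem \ref{IP} implies that $b_n\to0$.

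\section{Berry--Esseen estimate}

We now show that $b_n\le C/\sqrt n$. The telescoping and the induction below are in the tradition of the Lindeberg--Bergstr\"om method (compare \cite{Bolt}). The device of extracting a rate from a limit theorem that is uniform over a class is familiar from homogenization (see \cite{AL}). Until Theorem \ref{BE} the system belongs to $\NK$.

The first lemma extends the Central Limit Theorem to test functions which are controlled only at the unit scale. Put
$$
\osc f(y)=\sup_{|z-y|\le1}|f(z)-f(y)|.
$$

\begin{lem}\label{compare}
For every $\varepsilon>0$ there is $n_0=n_0(\varepsilon,K)\ge1$ with the following property. If $n\ge n_0$, $x\in\R$ and a Borel function $f$ satisfies
$$
|f(y)|\le Ae^{|y-x|/\sqrt n},\qquad \osc f(y)\le Be^{|y-x|/\sqrt n}\qquad\text{for $y\in\R$},
$$
then $|D_nf(x)|\le\varepsilon A+CB$, where $C$ does not depend on $\varepsilon$.
\end{lem}

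\begin{proof}
We may take $x=0$. Fix $R\ge1$ and $\eta\in(0,1/2)$. First replace $f$ with $y\mapsto\int_0^1f(y+t)\,\d t$. Then multiply it by $\chi(y/\sqrt n)$, where $0\le\chi\le1$ is $1$-Lipschitz, equals $1$ on $[-R,R]$ and vanishes outside $[-R-1,R+1]$. By \eqref{azuma} these operations change $D_nf(0)$ by at most $CB+CAe^{-R}$. The new function, still denoted by $f$, is Lipschitz, has compact support and satisfies
$$
\|f\|\le A':=e^{R+2}A,\qquad |f'(y)|\le B'e^{|y|/\sqrt n}\ \text{ a.e.},\qquad B':=B+eA/\sqrt n.
$$
If $0\le s\le n$ and $|u-v|\le2K$, then
\begin{equation}\label{near}
|P^sf(v)-P^sf(u)|\le CB'e^{|u|/\sqrt n}.
\end{equation}
This is clear for $s=0$, and for $s\ge1$ it follows from \eqref{incr} and \eqref{gauss}.

Put $r=\lfloor\eta n\rfloor$ and $\tilde f=P^rf$. For $u\le v$ take the coupling of Lemma \ref{cross}. On $\{\tau\le r\}$ apply \eqref{near} to the points $U_\tau,V_\tau$ with $s=r-\tau$, and on the complement use the bound on $\|f\|$. With the help of \eqref{azuma} we obtain
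$$
|\tilde f(v)-\tilde f(u)|\le CA'\,\frac{v-u+1}{\sqrt r}+CB'e^{|u|/\sqrt n}.
$$
Partition the line into intervals $J=(u_J,u_J+\eta\sqrt n\,]$, and let $\bar f$ be the step function equal to $\tilde f(u_J)$ on $J$. For large $n$ the last estimate gives $|\tilde f(y)-\bar f(y)|\le CA'\sqrt\eta+CB'e^{|y|/\sqrt n}$, whence
\begin{equation}\label{one}
|D_{n-r}(\tilde f-\bar f)(0)|\le CA'\sqrt\eta+CB'.
\end{equation}
Next,
\begin{equation}\label{two}
|D_{n-r}\bar f(0)|\le A'\sum_J\Big|\Prob(X^0_{n-r}\in J)-\int_J\varphi_{n-r}\Big|.
\end{equation}
For any $L\ge1$, the intervals meeting $[-L\sqrt n,L\sqrt n]$ contribute at most $CLb_{n-r}/\eta$ to this sum, and the others at most $C/L^2$. So for fixed $\eta$ the sum tends to $0$ as $n\to\infty$, uniformly over $\NK$.

It remains to compare $S_{n-r}\tilde f(0)$ with $S_nf(0)$. Write $\varphi=\varphi_{n-r}$. The Lebesgue measure is stationary, so $\int\varphi f=\int P^r(\varphi f)$. Therefore
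$$
\begin{aligned}
\Big|\int\varphi\,(P^rf-f)\Big|&\le A'\int\E|\varphi(y)-\varphi(X_r^y)|\,\d y\\
&\le A'\iint|\varphi'(t)|\,\Prob\big(|X_r^y-y|\ge|t-y|\big)\,\d y\,\d t\le CA'\sqrt{r/n}.
\end{aligned}
$$
Since also $\int|\varphi_{n-r}-\varphi_n|\le C\eta$, we have
\begin{equation}\label{three}
|S_{n-r}\tilde f(0)-S_nf(0)|\le CA'\sqrt\eta.
\end{equation}
Now $D_nf=D_{n-r}\tilde f+S_{n-r}\tilde f-S_nf$. Adding \eqref{one}, \eqref{two} and \eqref{three}, we get for the original function
$$
|D_nf(0)|\le CB+CA\big(e^{-R}+e^R\sqrt\eta+o(1)\big),
$$
where $o(1)$ tends to $0$ as $n\to\infty$ for fixed $R,\eta,K$. Choose first $R$, then $\eta$, and then $n_0$.
\end{proof}

The induction will be carried out for a primitive of $F_n$, namely
$$
\Delta_n(x,c)=D_n\psi_c(x)=\int_{-\infty}^cF_n(x,y)\,\d y.
$$
Let $a_n$ be the supremum of $|\Delta_n(x,c)|\,e^{|x-c|/\sqrt n}$ over all $x,c$ and all systems in $\NK$. Both \eqref{kbound} and \eqref{kint} remain true when $P^n$ is replaced with $S_n$. Consequently
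\begin{equation}\label{apriori}
a_n\le C\sqrt n,\qquad\int\Delta_n(x,c)\,\d x=0.
\end{equation}
We shall also use the second primitive
$$
\Theta_n(u,c)=\int_{-\infty}^u\Delta_n(x,c)\,\d x.
$$

\begin{lem}\label{kernel}
For $n\ge1$ the following statements hold:
\begin{itemize}
\item[(i)] $|\Theta_n(u,c)|\le a_n\sqrt n\,e^{-|u-c|/\sqrt n}$;
\item[(ii)] $\Theta_n(u,c)=-\Theta_n(c,u)$;
\item[(iii)] $|\Delta_n(x',c)-\Delta_n(x,c)|\le Ce^{-|x-c|/\sqrt n}$ whenever $|x'-x|\le1$.
\end{itemize}
\end{lem}

\begin{proof}
For $u\le c$, (i) follows from the definition. For $u>c$, use \eqref{apriori} to integrate over $(u,\infty)$ instead.

By \eqref{dual},
\begin{equation}\label{anti}
F_n(x,y)+F_n(y,x)=\Prob(X_n^x=y),
\end{equation}
which for given $x$ vanishes for all but finitely many $y$. The mixed increment of $\Theta_n$ over a rectangle is the integral of $F_n$ over that rectangle. So the function $\theta(u,c)=\Theta_n(u,c)+\Theta_n(c,u)$ satisfies
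$$
\theta(u,c)=\theta(u',c)+\theta(u,c')-\theta(u',c').
$$
As $u'\to-\infty$ and $c'\to+\infty$, the right-hand side tends to $0$ by (i). This proves (ii).

For (iii) let $I$ be the closed interval with endpoints $x,x'$. If $c\le x$, then \eqref{incr} and \eqref{gauss} give
$$
|P^n\psi_c(x')-P^n\psi_c(x)|=\int_{-\infty}^c\Prob(X_n^t\in I)\,\d t\le Ce^{-|x-c|/\sqrt n}.
$$
The same bound holds for $S_n$, because $(S_n\psi_c)'(y)=-\Phi((c-y)/\sqrt n)$. If $c>x$, apply this argument to $y\mapsto(y-c)^+$. That function differs from $\psi_c$ by an affine function, and $D_n$ annihilates affine functions.
\end{proof}

\begin{prop}\label{bounded}
The sequence $(a_n)$ is bounded by a constant depending only on $K$.
\end{prop}

\begin{proof}
An integer $N\ge4$ and a number $\varepsilon>0$ will be chosen at the end. Until then the constants $C$ do not depend on them. Write $n=Nm+r$ with $0\le r<N$, and assume that $m\ge n_0(\varepsilon,K)$. Fix $x,c\in\R$ and put $W(z)=e^{-|z|/\sqrt n}$. We shall repeatedly use the inequality $W(z+z')\le W(z)e^{|z'|/\sqrt n}$.

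For $0\le j<N$ let $t_j=n-(j+1)m$ and
$$
f_j(y)=D_mS_{t_j}\psi_c(y)=\int\Delta_m(y,v)\,\varphi_{t_j}(v-c)\,\d v.
$$
The telescoping identity $D_n=\sum_{j<N}P^{jm}D_mS_{t_j}+P^{Nm}D_r$ gives
\begin{equation}\label{tele}
\Delta_n(x,c)=\sum_{j=0}^{N-1}S_{jm}f_j(x)+\sum_{j=1}^{N-1}D_{jm}f_j(x)+P^{Nm}D_r\psi_c(x).
\end{equation}

By \eqref{apriori} and \eqref{azuma}, the last term is at most $C\sqrt N\,W(x-c)$ in absolute value. The definition of $a_m$ and Lemma \ref{kernel}(iii) give
$$
|f_j(y)|\le Ca_mW(y-c),\qquad\osc f_j(y)\le CW(y-c).
$$
For $j\ge1$ we have $W(y-c)\le W(x-c)e^{|y-x|/\sqrt{jm}}$. So Lemma \ref{compare} applies at time $jm$, and
\begin{equation}\label{rough}
\sum_{j=1}^{N-1}|D_{jm}f_j(x)|\le CN(\varepsilon a_m+1)\,W(x-c).
\end{equation}

We turn to the first sum in \eqref{tele}. Fix $j$ and put $s=jm$, $t=t_j$, $\alpha(u)=\varphi_s(u-x)$ and $\beta(v)=\varphi_t(v-c)$. Then
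$$
L_j:=S_{jm}f_j(x)=\iint\alpha(u)\Delta_m(u,v)\beta(v)\,\d u\,\d v.
$$
Since $s+t=n-m\in[3n/4,n]$, both $\varphi_{s+t}$ and $\varphi_{2(s+t)}$ are bounded by $Cn^{-1/2}W$. Recalling that $n\ge4m$, we get
\begin{equation}\label{ends}
|L_j|\le a_m\int e^{-|z|/\sqrt m}\,\varphi_{s+t}(x-c+z)\,\d z\le\frac{Ca_m}{\sqrt N}\,W(x-c).
\end{equation}
This bound will be used only for $j=0$ and $j=N-1$.

For the other values of $j$ we have $\min\{s,t\}\ge m\min\{j,N-1-j\}>0$. Integration by parts in $u$, followed by Lemma \ref{kernel}(ii), yields
$$
L_j=-\frac12\iint\Theta_m(u,u+z)\big(\alpha'(u)\beta(u+z)-\alpha'(u+z)\beta(u)\big)\,\d u\,\d z.
$$
The expression in parentheses is $\xi(0)-\xi(1)$, where $\xi(\theta)=\alpha'(u+\theta z)\beta(u+(1-\theta)z)$. The Gaussian densities satisfy $|\varphi_s^{(i)}|\le Cs^{-i/2}\varphi_{2s}$ for $i=0,1,2$. Hence, for $0\le\theta\le1$,
$$
\int|\xi'(\theta)|\,\d u\le\frac{C|z|}{\min\{s,t\}}\,\varphi_{2(s+t)}\big(x-c+(1-2\theta)z\big)
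\le\frac{C|z|\,e^{|z|/\sqrt n}}{\sqrt n\,\min\{s,t\}}\,W(x-c).
$$
Multiply this by the bound of Lemma \ref{kernel}(i) and integrate in $\theta$ and $z$. The result is
\begin{equation}\label{middle}
|L_j|\le\frac{Ca_m\,m^{3/2}}{\sqrt n\,\min\{s,t\}}\,W(x-c)\le\frac{Ca_m}{\sqrt N\,\min\{j,N-1-j\}}\,W(x-c).
\end{equation}

Substituting \eqref{rough}, \eqref{ends} and \eqref{middle} into \eqref{tele}, we arrive at
$$
a_n\le C\Big(\frac{\log N}{\sqrt N}+N\varepsilon\Big)a_m+CN.
$$
Choose $N$, and then $\varepsilon$, so that the coefficient of $a_m$ is at most $1/2$. These choices depend only on $K$. Then $a_n\le\frac12a_{\lfloor n/N\rfloor}+CN$ for $n\ge Nn_0$, while \eqref{apriori} bounds $a_n$ for smaller $n$. The proposition follows by induction.
\end{proof}

\begin{thm}\label{BE}
We have $b_n\le C/\sqrt n$ for $n\ge1$. Consequently, every non-lattice symmetric system $(\Gamma,p)$ satisfies
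$$
\sup_{x,y\in\R}\Big|\Prob(X_n^x\le y)-\Phi\Big(\frac{h(y)-h(x)}{\sqrt n}\Big)\Big|\le\frac C{\sqrt n}\qquad\text{for $n\ge1$},
$$
where $C$ depends only on $\min p$.
\end{thm}

\begin{proof}
Take a system in $\NK$. Let $n\ge2$, $m=\lfloor n/2\rfloor$ and $l=n-m$, and let $H$ be the indicator of $(-\infty,y]$. Then
$$
F_n(x,y)=D_nH(x)=D_lS_mH(x)+S_lD_mH(x)+D_lD_mH(x).
$$
Since $S_mH=-\int\psi_v\,\varphi_m'(v-y)\,\d v$ and $\|\varphi_m'\|\le C/m$, Proposition \ref{bounded} gives
$$
|D_lS_mH(x)|\le\frac Cm\int|\Delta_l(x,v)|\,\d v\le\frac C{\sqrt n}.
$$
By \eqref{anti}, $D_mH(u)=-F_m(y,u)$ for almost every $u$. Integrating by parts, we obtain in the same way
$$
|S_lD_mH(x)|=\Big|\int\varphi_l'(u-x)\,\Delta_m(y,u)\,\d u\Big|\le\frac C{\sqrt n}.
$$
The function $D_mH$ is bounded by $b_m$. For $u\le v$ we have $0\le P^mH(u)-P^mH(v)\le\Prob(X_m^y\in[u,v])$ by \eqref{dual}, so \eqref{conc} shows that $\osc D_mH\le C/\sqrt m$. If $l\ge n_0(1/4,K)$, Lemma \ref{compare} gives $|D_lD_mH(x)|\le b_m/4+C/\sqrt m$. As $n\le3m$, we conclude that
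$$
\sqrt n\,b_n\le\tfrac12\sqrt m\,b_m+C\qquad\text{for $n\ge2n_0(1/4,K)$}.
$$
Together with $b_n\le1$, this shows that $\sqrt n\,b_n\le C$.

By continuity of $\Phi$, the same estimate holds with $\{X_n^x<y\}$ in place of $\{X_n^x\le y\}$. The second assertion now follows from Proposition \ref{reduction} and the inclusions
$$
\{h(X_n^x)<h(y)\}\subset\{X_n^x\le y\}\subset\{h(X_n^x)\le h(y)\}.
$$
\end{proof}

\begin{rem}
No bound depending only on $n$ and $\min p$ can decay faster. Take the translations by $\pm1$ and $\pm a$ with equal probabilities, and let $a\to1$ through irrational values. For fixed $n$ the distributions converge to that of the simple random walk, which has an atom of order $n^{-1/2}$.
\end{rem}

\section{Local Limit Theorem}

Theorem \ref{BE} determines $\sqrt n\,\Prob(X_n^x\in I)$ up to an error bounded independently of $I$. Uniqueness of the stationary measure will remove this error.

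To treat intervals that move with $n$, we use limits of translated actions, as in \cite{Der}. For $(\Gamma,p)\in\NK$ and $c\in\R$ put $g^c(y)=g(y+c)-c$. By Lemma \ref{basic} and the Arzel\`a--Ascoli theorem, every sequence $(c_j)$ has a subsequence along which $g^{c_j}$ converges locally uniformly to a map $g^\infty$ for each $g\in\Gamma$. Relations pass to the limit, so $g\mapsto g^\infty$ extends to a homomorphism $G\to H^+$. Identity \eqref{length} and the value of $\sum_gp(g)A_g$ also pass to the limit. Hence the maps $g^\infty$ form a system in $\NK$, which we call a {\it limit system}.

\begin{lem}\label{local}
Let $(\Gamma,p)\in\NK$, and suppose that the translates by $c_j$ converge to a non-lattice limit system. Let $n_j\to\infty$ and $x_j\in\R$ be such that $\varphi_1((c_j-x_j)/\sqrt{n_j})\to\theta$. Then the measures
$$
\rho_j=\sqrt{n_j}\;\Prob\big(X_{n_j}^{x_j}-c_j\in\cdot\,\big)
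$$
converge vaguely to $\theta$ times the Lebesgue measure.
\end{lem}

\begin{proof}
By \eqref{conc} the sequence $(\rho_j)$ is vaguely relatively compact. So we may assume that it converges to a Radon measure $\rho$, which we have to identify.

Since $\Prob(w_2={\rm id})\ge\sum_gp(g)^2\ge1/K$, we can write $P^2=K^{-1}{\rm Id}+(1-K^{-1})Q$ with a Markov operator $Q$. We use a standard binomial argument (compare \cite{KO}). We have $P^{2i}=\sum_lB_i(l)Q^l$, where $B_i$ is the binomial distribution with parameters $i$ and $1-K^{-1}$. By unimodality,
$$
\|P^{2i+2}-P^{2i}\|\le\sum_l|B_i(l-1)-B_i(l)|=2\max_lB_i(l)\longrightarrow0\qquad\text{as $i\to\infty$}.
$$
Let $f$ be continuous with compact support and put $f_j=f(\cdot-c_j)$. Denote by $P_j$ and $P_\infty$ the operators of the translated systems and of the limit system. With $n=n_j$ and $i=\lfloor n/4\rfloor$, estimate \eqref{conc} gives
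$$
\Big|\int(P_j^2f-f)\,\d\rho_j\Big|=\sqrt n\,\big|(P^{n+2}-P^n)f_j(x_j)\big|\le\sqrt n\,\|P^{2i+2}-P^{2i}\|\,\|P^{n-2i}f_j\|\longrightarrow0.
$$
The functions $P_j^2f$ are supported in a fixed compact set and converge uniformly to $P_\infty^2f$. Hence $\rho$ is stationary for $P_\infty^2$.

The operator $P_\infty^2$ corresponds to a symmetric system whose group has index at most two in the group of the limit system. A discrete orbit of the smaller group would give a discrete orbit of the larger one, so this system is non-lattice too. By Theorem \ref{known}, $\rho$ is $\kappa$ times the Lebesgue measure for some $\kappa\ge0$. Theorem \ref{BE} gives $|\rho_j((-L,L])-2L\theta|\le C+o(1)$ for every fixed $L$. Thus $2L|\kappa-\theta|\le C$ for all $L$, that is, $\kappa=\theta$.
\end{proof}

\begin{thm}\label{LLT}
Let $(\Gamma,p)$ be a non-lattice symmetric system, and let $\nu$ be its stationary measure normalized by \eqref{norm}. For every bounded interval $I$, with left endpoint $c$,
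\begin{equation}\label{llt}
\lim_{n\to\infty}\ \sup_{x\in\R}\Big|\sqrt{2\pi n}\;\Prob(X_n^x\in I)-\nu(I)\exp\Big(-\frac{(h(c)-h(x))^2}{2n}\Big)\Big|=0.
\end{equation}
In particular, $\sqrt{2\pi n}\,P^nf\to\int f\,\d\nu$ uniformly on compact sets for every continuous $f$ with compact support.

If $G$ admits no homomorphism onto $\Z$, then for each $L>0$ the convergence in \eqref{llt} is uniform over all intervals with $\nu(I)\le L$.
\end{thm}

\begin{proof}
If $I$ has endpoints $c\le c'$, then $\nu(I)=h(c')-h(c)$ and
$$
\{h(c)<h(X_n^x)<h(c')\}\subset\{X_n^x\in I\}\subset\{h(c)\le h(X_n^x)\le h(c')\}.
$$
By Proposition \ref{reduction} we may therefore assume that the system belongs to $\NK$ and that $\nu$ is the Lebesgue measure. This replaces $G$ with a quotient of $G$.

Suppose that \eqref{llt} fails along some $n_j\to\infty$ and $x_j$. After passing to a subsequence the exponential factor converges, and Lemma \ref{local} with $c_j=c$ gives a contradiction. The statement about $P^nf$ follows by uniform approximation of $f$ with step functions.

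Now assume that $G$ does not map onto $\Z$. A system in $\NK$ has no common fixed point, by Lemma \ref{basic}, so its orbits are unbounded in both directions. A discrete orbit of a limit system would thus be order isomorphic to $\Z$. The group $G$ would act on it transitively by translations, which is excluded. Hence all limit systems are non-lattice.

Suppose that uniformity fails along $n_j\to\infty$, points $x_j$ and intervals $I_j$ with left endpoints $c_j$ and lengths at most $L$. Pass to a subsequence along which the translates by $c_j$ converge, the lengths tend to some $\ell$, and $\varphi_1((c_j-x_j)/\sqrt{n_j})\to\theta$. The limit measure in Lemma \ref{local} has no atoms, so $\rho_j(I_j-c_j)\to\theta\ell$. This is again a contradiction.
\end{proof}

\begin{rem}
The uniform statement holds exactly when all limit systems are non-lattice. Sufficiency has just been proved. Conversely, in the normalized coordinate, let the limit along $(c_j)$ have a discrete orbit through $x$, and let $I$ be a non-degenerate compact interval missing this orbit. For every $n$ we have $\Prob(X_n^{x+c_j}\in I+c_j)=0$ when $j$ is large, so uniformity fails. This happens if all elements of $\Gamma$ are integer translations near $+\infty$, as in the usual action of Thompson's group $F$, because the limit actions at $+\infty$ then factor through a cyclic group.
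\end{rem}

\section{Occupation times and ordered groups}

The ratio ergodic theorem of \cite{DKNP} compares the numbers of visits to two intervals. With the method of moments of Darling and Kac \cite{DK} we can now describe these numbers themselves.

\begin{prop}
Let $(\Gamma,p)$ be a non-lattice symmetric system, let $x\in\R$, and let $I$ be a bounded interval with $\nu(I)>0$. Put $T_n=\#\{1\le i\le n:X_i^x\in I\}$. Then $T_n/(\nu(I)\sqrt n)$ converges in law to $|Z|$, where $Z$ is standard normal.
\end{prop}

\begin{proof}
By Theorem \ref{LLT}, $\Prob(X_l^y\in I)\sim\nu(I)/\sqrt{2\pi l}$ uniformly for $y\in I\cup\{x\}$. For fixed $k$, apply the Markov property to
$$
\E\binom{T_n}k=\sum_{1\le i_1<\cdots<i_k\le n}\Prob(X_{i_1}^x\in I,\ldots,X_{i_k}^x\in I).
$$
The terms in which one of the gaps $l_1=i_1$, $l_2=i_2-i_1,\ldots$ is below a fixed bound contribute $O(n^{(k-1)/2})$. Hence, by Dirichlet's integral,
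$$
\E\binom{T_n}k\sim\Big(\frac{\nu(I)}{\sqrt{2\pi}}\Big)^k\sum_{l_1+\cdots+l_k\le n}(l_1\cdots l_k)^{-1/2}\sim\frac{\nu(I)^k(n/2)^{k/2}}{(k/2)!},
$$
where $(k/2)!$ is defined by Euler's Gamma function. So the $k$-th moment of $T_n/(\nu(I)\sqrt n)$ tends to $k!\,2^{-k/2}/(k/2)!=\E|Z|^k$. These moments determine the law of $|Z|$.
\end{proof}

The last application does not mention an action. It says that symmetric random walks are asymptotically Gaussian with respect to any left-invariant order.

\begin{prop}
Let $G$ be a non-trivial group with a left-invariant total order $\preceq$. Let $w_n$ be the random walk driven by a symmetric probability $p$ whose support is finite and generates $G$. There is a non-decreasing function $\mathfrak h:G\to\R$ such that
$$
\sup_{a\in G}\big|\Prob(w_n\preceq a)-\Phi(\mathfrak h(a)/\sqrt n)\big|\le\frac C{\sqrt n}\qquad\text{for $n\ge1$},
$$
where $C$ depends only on the smallest positive value of $p$. If $G$ admits no homomorphism onto $\Z$, then in addition
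$$
\lim_{n\to\infty}\sqrt{2\pi n}\;\Prob(a\preceq w_n\preceq b)=\mathfrak h(b)-\mathfrak h(a)\qquad\text{for $a\preceq b$}.
$$
\end{prop}

\begin{proof}
The dynamical realization of the order (see \cite{DNR}) is an embedding of $G$ into $H^+$, without common fixed points, such that $a\preceq b$ if and only if $a(0)\le b(0)$. If it has no discrete orbit, put $\mathfrak h(a)=h(a(0))$ and apply Theorems \ref{BE} and \ref{LLT}.

Otherwise enumerate a discrete orbit increasingly as $(o_k)_{k\in\Z}$, with $o_0\le0<o_1$. Then $a(o_k)=o_{k+\chi(a)}$ for a homomorphism $\chi$ of $G$ onto $\Z$, so only the first assertion is at issue. The function $\chi$ is non-decreasing, since $o_{\chi(a)}\le a(0)<o_{\chi(a)+1}$. Put $\mathfrak h=\chi/\sigma$, where $\sigma^2=\sum_gp(g)\chi(g)^2$. The translations by $\mathfrak h(g)$ form a normalized system, and we conclude as at the end of the proof of Theorem \ref{BE}.
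\end{proof}

\begin{rem}
Symmetry was used to make one coordinate serve two purposes: it turns the chain into a martingale and the stationary measure into the Lebesgue measure. It also gave the duality \eqref{dual} and the cancellation in \eqref{middle}. Our arguments therefore do not cover the non-symmetric recurrent systems of \cite{BBS}, and we do not know which of those satisfy a Local Limit Theorem.
\end{rem}

\end{document}
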